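\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\hC}{\widehat{\CC}}
\newcommand{\pa}{\partial}
\newcommand{\Cal}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\demo}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Fatou Boundaries of Quadratic Rational Maps
\thanks{{\it Math Subject Classification} 37F10, 37F20, 30D05.
\newline {\it Key words.} Fatou components, local connectivity, Makienko's
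conjecture, maximal entropy measure, hyperbolic components}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study attracting basins of period $\ge 2$ for quadratic rational maps, with
no expansion assumed along the second critical orbit. Outside an explicit
exceptional set of maps, we show that every component of such a basin has locally
connected boundary. These boundaries are then null for the maximal entropy
measure, unless there are just two Fatou components, and Makienko's conjecture
follows when there is no Siegel disk. The main step is to prove that the Julia
set is locally connected for every map on the boundary of a bitransitive
hyperbolic component whose internal angle is not periodic, however recurrent its
critical point. The exceptional set arises from the countably many periodic
angles. We expect it to be empty, but do not prove this.
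\end{abstract}

\section{Introduction}\label{s1}

Let $R$ be a rational map of $\hC$ of degree at least two, with Fatou set
$\Cal F$, Julia set $\Cal J$, and measure of maximal entropy $\lambda$. Our
concern is the boundary of a component $\Cal O$ of $\Cal F$. By Theorem 1.1 of
\cite{HT}, a cycle $U_0,\dots,U_{p-1}$ of Fatou components satisfies either
\beq
\lambda(\pa\Cal O)=0\ \text{ for each component $\Cal O$ that lands in the cycle,}
\label{1.1}
\eeq
or
\beq
\pa U_0=\cdots=\pa U_{p-1}=\Cal J.
\label{1.2}
\eeq
Hawkins and Taylor show that, when $\Cal F$ has infinitely many components,
\eqref{1.2} can hold only for a completely invariant component, provided
$\Cal J$ is disconnected or $R$ is geometrically finite. (The latter means that
the critical points in $\Cal J$ have finite orbits. A connected Julia set is then
locally connected \cite{TY}.)

Removing this proviso would prove {\it Makienko's conjecture}: if every point of
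$\Cal J$ lies on the boundary of a Fatou component, then some component is
completely invariant under $R^2$. The conjecture is known when $\Cal J$ is locally
connected \cite{Q}, and more generally when $\Cal J$ is not an indecomposable
continuum \cite{CMMR}. Such conditions are usually verified by assuming some
expansion along the critical orbits, or by building a puzzle. Puzzles show that
bounded attracting components of polynomials are Jordan domains \cite{RY}. They
are also available for quadratic rational maps with an attracting cycle of period
two \cite{AY}, and \cite{Tim} gives topological models for maps on the boundary
of the outer hyperbolic component in that family. We know of no such results for
general periods.

Here we treat quadratic maps with an attracting cycle of any period $p\ge2$.
(An attracting fixed point of a quadratic map has a completely invariant basin.)
Let $V$ be the curve of quadratic maps with a marked critical point $a_0$ of exact
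period $p$. Concretely, we take
$$
R(z)=1+\frac az+\frac b{z^2},\ \ a_0=0\quad(p\ge3),\qquad
R(z)=\frac a{z^2+2z},\ \ a_0=\infty\quad(p=2),
$$
which omits only the map $1/z^2$. We regard $V$ as a finite union of punctured
compact Riemann surfaces. Set $a_i=R^i(a_0)$ for $i\in\ZZ/(p)$, let $U_i$ be the
Fatou component containing $a_i$, and let $c$ be the other critical point. The
Julia sets of these maps are connected \cite{Mil1}. The set
$$
\Cal B=\{R\in V: c\in U_0\cup\cdots\cup U_{p-1}\}
$$
is a finite union of hyperbolic components, called {\it bitransitive}
\cite{Rees}. On each such component $B$ we have $c\in U_m$ for a fixed $m\neq0$.
For $R\notin\Cal B$ there are unique Riemann maps $\varphi_i^R:\DD\to U_i$ with
\beq
R\circ\varphi_0^R(z)=\varphi_1^R(z^2),\qquad
R\circ\varphi_i^R=\varphi_{i+1}^R\quad(i\ne0).
\label{1.3}
\eeq

Suppose $R_n\in B$ and $R_n\to R\in\pa B$. The components $U_i(R_n)$ have Riemann
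maps $\varphi_{i,n}$, sending $0$ to $a_i$, that converge to $\varphi_i^R$. Indeed,
these maps form a normal family, and the image of a limit both contains $U_i(R)$
and is attracted to the cycle. Since $R\notin\Cal B$, the points
$\varphi_{m,n}^{-1}(c)$ tend to $\pa\DD$. We call any of their limits $\zeta$ a
{\it limiting angle} of $R$. The {\it impression} of $\zeta$ is the set of
$R\in\pa B$ having $\zeta$ as a limiting angle. We say $\zeta$ is {\it periodic} if
$\zeta^{2^k}=\zeta$ for some $k\ge1$. Our first goal is the following.

\begin{theorem}\label{t1.1}
Let $B$ be a bitransitive component, and let $Q$ be its postcritically finite
center, with Julia set $\Cal J_Q$ (for $p=2$, $Q(z)=1/z^2$). If $R\in\pa B$ has a
limiting angle that is not periodic, then there is a continuous surjection
$\Phi:\Cal J_Q\to\Cal J$ with $\Phi\circ Q=R\circ\Phi$. In particular, $\Cal J$ is
locally connected.
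\end{theorem}

Let $\Cal E$ be the union of the impressions of the periodic angles, over all $B$.
Call $R\in V$ {\it exceptional} if it is not geometrically finite and either
\beq
R\in\Cal E,
\tag{A}
\eeq
or
\beq
\aligned
&\text{$R$ lies in a non-hyperbolic stable component of $V$}\\
&\text{whose harmonic measure is carried by $\Cal E$.}
\endaligned
\tag{B}
\eeq
If a non-hyperbolic quadratic map $R$ has an attracting cycle of period $p$,
quasiconformal surgery produces a map $R^\flat\in V$ and a homeomorphism of $\hC$
that matches the basins and conjugates the two maps on their Julia sets
(cf.~\cite{CG}, \S VI.5). We call $R$ exceptional if $R^\flat$ is. Hyperbolic maps
are not exceptional.

\begin{theorem}\label{t1.2}
Let $R$ be a quadratic rational map with an attracting cycle of period $p\ge2$, and
assume $R$ is not exceptional. Then $\pa\Cal O$ is locally connected for each
component $\Cal O$ of the basin of this cycle.
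\end{theorem}

This has the following consequence for the question of \cite{HT}.

\begin{corollary}\label{c1.3}
In the setting of Theorem \ref{t1.2}, either $\Cal F$ has exactly two components, or
$\lambda(\pa\Cal O)=0$ for each component $\Cal O$ of the basin. If in addition $R$
has no Siegel disk, then Makienko's conjecture holds for $R$.
\end{corollary}

\demo
If \eqref{1.1} fails, then \eqref{1.2} holds, so $\Cal J$ is locally connected. By
\cite{Q}, some component is completely invariant under $R^2$. If $\Cal F$ has
infinitely many components, Proposition 3.2 of \cite{HT}, applied to $R^2$, says
that all other components have null boundary. This contradicts
$\pa U_0=\pa U_1=\Cal J$. Hence $\Cal F$ has finitely many components, and so
exactly two.

Now assume there is no Siegel disk. There is no Herman ring, since $\Cal J$ is
connected. If $R$ has a second cycle of Fatou components, it is geometrically
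finite, and \cite{Q} applies. Otherwise the basin is all of $\Cal F$. Then either
$\Cal F$ has two components, each completely invariant under $R^2$, or
$\lambda$-almost every point lies on no Fatou boundary.
\qed

These results fall short of Makienko's conjecture. They concern degree two and
attracting basins, and we have not shown that the exceptional set is empty. It is
empty if each periodic angle has an impression that is empty or a single parabolic
map, which is what we expect. The analogous bounded components of cubic polynomials
are known to be Jordan disks \cite{W}.

In \S\ref{s2} we handle maps outside $\ov{\Cal B}$ by varying the parameter. In
\S\S\ref{s3}--\ref{s4} we build a topological limit of the maps $R_n$, by pinching
the sphere of $Q$ along a family of arcs. In \S\S\ref{s5}--\ref{s6} we show that the
conformal structures do not degenerate, and prove the two theorems. An appendix
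gives examples.

Several ideas come from earlier work. Moving a basin holomorphically is familiar
from polynomial families (cf.~\cite{Roe}). Limits of harmonic measures for
degenerating Blaschke products are studied in \cite{McM2}, and pinching with
geometrically finite limits in \cite{CT}. Dividing all moduli by the worst one
follows the near-degenerate approach of Kahn \cite{K}. Lemma \ref{l4.4} adapts the
construction of nice sets in \cite{RL}, and the divergence argument in Proposition
\ref{p5.2} is that of Branner--Hubbard and Yoccoz (cf.~\cite{Mil2}). We apply it to
the pinched sphere, before anything is known about the geometry of $R$, and then
combine it with a length-area estimate in the sphere of $Q$.

\section{Maps outside the bitransitive components}\label{s2}

On the closed set $V\setminus\Cal B$, the maps $\varphi_i^R$ depend continuously on
$R$, and in its interior they depend holomorphically on $R$. This is true of their
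germs at $0$, and extends to $\DD$ by normality. By Carath\'eodory's theorem,
$\pa U_i$ is locally connected if and only if $\varphi_i^R$ is uniformly
continuous. Let $\Cal W$ be a component of $V\setminus\ov{\Cal B}$.

\begin{proposition}\label{p2.1}
Either each $\pa U_i$ is locally connected for all $R\in\Cal W$, or $\Cal W$ is a
non-hyperbolic stable component of $V$, with nonempty boundary.
\end{proposition}

\demo
The maps $\varphi_i^R$ define a holomorphic motion of $U_i$ over $\Cal W$, which
extends to $\ov U_i$ by the $\lambda$-lemma \cite{MSS}. So it suffices to find one
geometrically finite map in $\Cal W$. If $\Cal W$ meets the bifurcation locus,
Montel's theorem gives a parameter in $\Cal W$ at which $c$ is preperiodic.
Otherwise $\Cal W$ is a stable component, since its boundary lies in $\pa\Cal B$,
and we are done if it is hyperbolic. Its boundary is nonempty, because a stable
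algebraic family is trivial or consists of Latt\`es maps \cite{McM1}.
\qed

If $\pa\Cal W\ne\emptyset$, then $\Cal W$ omits an open subset of its component of
$V$. Hence $\Cal W$ has harmonic measures $\omega_R$, and these give no mass to the
punctures of $V$.

\begin{proposition}\label{p2.2}
Assume $\pa U_i$ is locally connected for a set of parameters in $\pa\Cal W$ of
positive harmonic measure. Then it is locally connected for all $R\in\Cal W$.
\end{proposition}

\demo
For $R\notin\Cal B$, use the coordinate on $\hC$ in which $a_i=0$ and
$\varphi_{i+1}^R(z)=1/z+O(1)$. It varies continuously with $R$, and holomorphically
over $\Cal W$. The complement of $U_{i+1}$ is a continuum of capacity one containing
$0$, so $|\varphi_i^R|\le4$. Set
$$
\rho_j(R)=\sup\{|\varphi_i^R(z)-\varphi_i^R(z')|:\ z,z'\in\DD,\ |z-z'|<1/j\}.
$$
For fixed $z\neq z'$, the function $\log|\varphi_i^R(z)-\varphi_i^R(z')|$ is
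harmonic in $R\in\Cal W$, bounded above, and continuous up to $\pa\Cal W$. Therefore
$$
\log\rho_j(R)\le\int_{\pa\Cal W}\log\rho_j\,d\omega_R,\qquad R\in\Cal W.
$$
The functions $\rho_j$ are bounded by $8$, decrease with $j$, and tend to $0$ on a
set of positive measure. By monotone convergence, $\rho_j(R)\to0$.
\qed

\section{Degenerating Blaschke products}\label{s3}

From here through the proof of Theorem \ref{t1.1}, we fix a sequence $R_n\in B$ with
$R_n\to R\in\pa B$ and $\varphi_{m,n}^{-1}(c)\to\zeta$, where $\zeta$ is not
periodic. We pass to subsequences without changing notation.

The maps $b_{i,n}=\varphi_{i+1,n}^{-1}\circ R_n\circ\varphi_{i,n}$ are Blaschke
products fixing $0$, of degree two for $i=0,m$ and of degree one otherwise. By
\eqref{1.3} they converge to
$$
b_0(z)=z^2,\qquad b_i(z)=z\quad(i\ne0).
$$
The convergence is uniform on $\ov\DD$, except that for $i=m$ it is uniform only
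away from $\zeta$, which is the limit of the second zero of $b_{m,n}$.

Write $S$ for the sphere on which $Q$ acts. Pilgrim \cite{Pil} proved that if a
postcritically finite map has exactly two critical points and is not conjugate to a
polynomial, then all its Fatou components are Jordan domains. This applies to $Q$.
We identify the closures of its periodic components with closed unit disks
$\ov\DD_i$, $i\in\ZZ/(p)$, so that $Q:\ov\DD_i\to\ov\DD_{i+1}$ is
$$
s_i(\xi)=\xi^2\quad(i=0,m),\qquad s_i(\xi)=\xi\quad\text{otherwise}.
$$
Since $R_n$ and $Q$ lie in one hyperbolic component, some orientation-preserving
homeomorphism $\hC\to S$ conjugates them on their Julia sets and matches their
periodic components \cite{MSS}. It induces circle homeomorphisms
$h_{i,n}:\pa\DD\to\pa\DD_i$ with $h_{i+1,n}\circ b_{i,n}=s_i\circ h_{i,n}$.

\begin{lemma}\label{l3.1}
Along a subsequence, $h_{i,n}^{-1}$ converges uniformly to a continuous monotone map
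$q_i:\pa\DD_i\to\pa\DD$ of degree one. The fiber $q_{m+1}^{-1}(\zeta)$ is a single
point $y$. The fiber $I=q_m^{-1}(\zeta)$ is a closed half circle with endpoints
$\pm x$, where $x^2=y$. Outside the interior of $I$,
\beq
q_{i+1}\circ s_i=b_i\circ q_i.
\label{3.1}
\eeq
\end{lemma}

\demo
The first return map of the $b_{i,n}$ has derivative at least $2$ on the circle, and
that of the $s_i$ is $\xi^4$. So $h_{i,n}^{-1}$ takes arcs of less than $4^{-k}$
turns to arcs of at most $2^{-k}$ turns. This gives equicontinuity, and in the limit
\eqref{3.1} holds outside $I$.

Since $\zeta$ is not periodic, the forward images of the arc $q_{m+1}^{-1}(\zeta)$
never meet $I$. By \eqref{3.1} each of them lies in a fiber, so none is a whole
circle. Hence this arc is a point $y$. As $\xi$ runs over the complement of $I$, the
point $q_{m+1}(\xi^2)=q_m(\xi)$ makes one turn from $\zeta$ to $\zeta$, so $\xi^2$
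makes one turn from $y$ to $y$. The remaining assertions follow.
\qed

For $z\in\ov\DD$, let $\nu_{n,z}$ be the image under $h_{i,n}$ of harmonic measure at
$z$ (a point mass if $|z|=1$). Harmonic measure is preserved by Blaschke products, so
\beq
\nu_{n,b_{i,n}(z)}=(s_i)_*\nu_{n,z}.
\label{3.2}
\eeq
Write $\beta(\nu)=\int\xi\,d\nu$ for the barycenter of a measure. Then
$H_{i,n}(z)=\beta(\nu_{n,z})$ is the Poisson integral of $h_{i,n}$. It is a
homeomorphism $\ov\DD\to\ov\DD_i$, by the Rad\'o--Kneser--Choquet theorem \cite{Du}.

We modify the homeomorphism $\hC\to S$ inside the Fatou set of $R_n$. On $U_i(R_n)$
we use $H_{i,n}\circ\varphi_{i,n}^{-1}$, and on the other components we lift by the
first entry maps, which are conformal. The diameters of the components tend to $0$, so
we obtain a homeomorphism $\Psi_n:\hC\to S$. Put $g_n=\Psi_nR_n\Psi_n^{-1}$, and let
$\tau_n$ and $\tau$ be the deck involutions of $R_n$ and $Q$. By \eqref{3.2} and the
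M\"obius invariance of harmonic measure,
\beq
g_n=Q\ \text{ outside }\DD_0\cup\DD_m,\qquad \Psi_n\circ\tau_n=\tau\circ\Psi_n.
\label{3.3}
\eeq

On $\DD$, the maps $H_{i,n}$ converge to a harmonic map $H_i$. The measures
$\nu_{n,0}$ converge to the non-atomic measure with distribution function $q_i$. Its
support $G_i$ is the complement of the interiors of the fibers of $q_i$. Thus
\beq
s_i(G_i)=G_{i+1},\qquad y\in G_{m+1},\qquad G_m\cap\operatorname{int}I=\emptyset.
\label{3.4}
\eeq
We may assume that the compact sets $\{\nu_{n,z}:z\in\ov\DD\}$ converge, in the
Hausdorff sense, to a compact set $\Cal M_i$ of measures on $\pa\DD_i$.

\begin{lemma}\label{l3.2}
Each $\nu\in\Cal M_i$ is of one of three types.
\begin{enumerate}
\item[(a)] It is a point mass.
\item[(b)] Its support consists of the two endpoints of an arc that lies in a fiber of
$q_i$ and is mapped homeomorphically onto $I$ by an iterate of $Q$.
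\item[(c)] It has no atoms, and some forward image of it has barycenter in some
$H_j(\DD)$.
\end{enumerate}
The map $\beta:\Cal M_i\to\ov\DD_i$ is a homeomorphism. In case (b), every point of the
chord joining the two endpoints is the barycenter of a measure in $\Cal M_i$ carried by
those endpoints.
\end{lemma}

\demo
Let $\nu=\lim\nu_{n,z_n}$ with $z_n\in\DD$, and let $\nu^k$ be the $k$th image of $\nu$.
We may assume that for each $k$ the $k$th image of $z_n$ converges to some
$w_k\in\ov\DD$. If some $|w_k|<1$, then $\nu^k$ has no atoms and has barycenter
$H_{i+k}(w_k)$, and we have (c).

Otherwise each $\nu^k$ is carried by the fiber over $w_k$. Assume $\nu$ is not a point
mass, and let $A$ be the smallest subarc of the fiber over $w_0$ that carries $\nu$. We
claim that $A$ is mapped homeomorphically into the successive fibers until it becomes
$I$. By \eqref{3.1}, a fiber other than $I$ is mapped injectively into a fiber. If an
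image $A'$ of $A$ is a proper subarc of $I$, then $s_m$ is injective on $A'$, and sends
its endpoints to two distinct points of one fiber. That fiber is not $\{y\}$, so it
omits $y$. Hence it contains $s_m(A')$, which is the arc between these two points that
omits $y$. This proves the claim. Since arcs are expanded, the $k$th image of $A$ equals
$I$ for some $k$. Then $y$ lies in the support of $\nu^{k+1}$, which is therefore
carried by the fiber $\{y\}$. So $\nu^k$ is carried by $\pm x$, and we have (b).

The map $\beta$ is onto, since each $H_{i,n}$ is. To see that it is injective, let $\nu$
and $\nu'$ come from sequences $z_n$ and $z_n'$, and suppose $\beta(\nu)=\beta(\nu')$.
If the hyperbolic distance from $z_n$ to $z_n'$ tends to infinity, then $\nu$ and $\nu'$
are carried by two closed arcs with disjoint interiors. Both must then be carried by the
common endpoints, so $\nu=\nu'$. If the distance stays bounded along a subsequence, then
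$\nu$ and $\nu'$ are equivalent, by Harnack's inequality. In cases (a) and (b) they are
therefore equal. In case (c), take automorphisms $M_n$ of $\DD$ with $M_n(0)=z_n$. A
subsequence of $H_{i,n}\circ M_n$ converges to the Poisson integral of a boundary map
with distribution $\nu$. The image of this harmonic map does not lie in a line, so as a
limit of univalent harmonic maps it is univalent \cite{Du}. Thus the distance tends to
$0$, and again $\nu=\nu'$. The same dichotomy, applied to $\nu$ and the measure whose
barycenter is a point of the chord, gives the last assertion.
\qed

We call the closed chords arising in case (b) {\it leaves}, and the barycenters in case
(c) {\it gap points}. We extend both notions to the other Fatou components of $Q$ by
pulling back. Thus $S$ is the union of $\Cal J_Q$, the leaves, and the gap points. The
proof above shows that the gap points form an open set, and that
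\beq
\aligned
&\text{near a gap point, in suitable conformal coordinates on the Fatou}\\
&\text{components of $R_n$, the maps $\Psi_n$ form a precompact family}\\
&\text{all of whose limits are homeomorphisms.}
\endaligned
\label{3.5}
\eeq
The diameter $L=[-x,x]$ of $\ov\DD_m$ is a leaf. Indeed, the limit measure at the
critical point $c$ is symmetric and is carried by $I$.

By \eqref{3.2} and Lemma \ref{l3.2}, the maps $g_n$ converge uniformly to a continuous
map $g:S\to S$. It equals $Q$ outside $\DD_0\cup\DD_m$, and on $\ov\DD_i$ it is given by
$g(\beta(\nu))=\beta((s_i)_*\nu)$. It collapses $L$ to $y$, maps every other leaf
homeomorphically onto a leaf, and maps gap points to gap points. On $\DD$ we have
$g\circ H_i=H_{i+1}\circ b_i$. Each leaf is mapped onto $L$ after finitely many steps,
the number of which we call its {\it generation}. Set $y_k=Q^k(y)$.

\begin{lemma}\label{l3.3}
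No $y_k$ is an endpoint of a leaf. The leaves are pairwise disjoint, their diameters tend
to $0$, and they form a locally finite family in the Fatou set of $Q$.
\end{lemma}

\demo
If some $y_k$ were an endpoint of a leaf, one of $\pm x$ would be periodic under $Q$, and
we would have $y_{jp-1}\in I$ for some $j\ge1$. But by \eqref{3.1},
\beq
q_m(y_{jp-1})=\zeta^{2^j}\neq\zeta.
\label{3.6}
\eeq
Distinct leaves have disjoint interiors, by Lemma \ref{l3.2}. If two leaves of different
generations share an endpoint, then again one of $\pm x$ is periodic. Suppose two leaves
of the same generation share an endpoint. The iterates of $Q$ are locally injective on
$\Cal J_Q$, and $\DD_m$ is a Jordan domain. So the two leaves lie in one component and
cut off the same preimage of $I$, and they coincide. The rest follows because there are
finitely many leaves of each generation and $Q$ is hyperbolic.
\qed

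\section{The pinched sphere}\label{s4}

Let $\pi:S\to\Sigma$ be the map that collapses each leaf to a point. By Lemma \ref{l3.3}
and Moore's theorem \cite{Dav}, $\Sigma$ is a sphere, and the $\pi$-preimages of continua,
open disks and open annuli are again of these types. Fix a metric on $\Sigma$. The maps
$g$ and $\tau$ descend to maps $F$ and $\tau$ of $\Sigma$. Set
$$
\chi_n=\pi\circ\Psi_n,\qquad \Cal J_F=\pi(\Cal J_Q),\qquad c_*=\pi(L).
$$
Then $\Cal J_F$ is completely invariant, $c_*$ is not periodic, and
\beq
\sup_{\hC}\ \operatorname{dist}(\chi_n\circ R_n,\,F\circ\chi_n)\to0,\qquad
\chi_n\circ\tau_n=\tau\circ\chi_n.
\label{4.1}
\eeq
Every point outside $\Cal J_F$ is attracted to the cycle formed by the points
$\pi(H_i(0))$, which we call the {\it central cycle}.

\begin{lemma}\label{l4.1}
The map $F$ is a branched covering of degree two, with deck involution $\tau$. Its
critical points are $c_*$ and a point of the central cycle.
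\end{lemma}

\demo
The involution $\tau$ of $\Sigma$ fixes exactly $c_*$ and $\pi(H_0(0))$, and
$F\circ\tau=F$. So it suffices to show that each fiber of $F$ is a single $\tau$-orbit.

Over a gap point outside $\DD_1\cup\DD_{m+1}$, the maps $g$ and $Q$ have the same fiber.
Over a gap point inside, we use \eqref{3.5} and the identity
$\rho(b(z),b(z'))=\rho(z,z')\,\rho(\sigma z,z')$. Here $\rho$ is the pseudo-hyperbolic
distance, and $b$ is a Blaschke product of degree two with involution $\sigma$.

Over a point of $\Cal J_F$, each point of the fiber is represented in $\Cal J_Q$, where
$g=Q$. This settles the case of a point that is not a collapsed leaf. Given a leaf
$\ell$, any $g$-preimage of an interior point of $\ell$ lies on a leaf $\ell'$. The four
$Q$-preimages of the endpoints of $\ell$ are then the endpoints of $\ell'$ and
$\tau\ell'$.
\qed

We next show that the critical orbit of $F$ cannot shadow itself. Some care is needed,
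since two points of one circle $\pa\DD_i$ may be joined by a leaf of a neighboring
component.

\begin{lemma}\label{l4.2}
There is $\delta_0>0$ such that, for each $j\ge1$, the distance from $\pi(y_k)$ to
$\pi(y_{k+jp})$ exceeds $\delta_0$ for some $k\ge0$.
\end{lemma}

\demo
Let $X_i\subset G_i$ be the closure of $\{y_k: m+1+k\equiv i \pmod p\}$. We claim that two
points of $X_i$ with the same image under $\pi$ have the same image under $q_i$. Granting
this, compactness gives $\delta_0$ such that points of $X_i$ within $\delta_0$ in $\Sigma$
have $q_i$-images within one tenth of a turn. The squaring map is expansive and
$\zeta^{2^j}\ne\zeta$, so the lemma follows from \eqref{3.1}.

Two such points, if distinct, are the endpoints of a leaf. If this leaf lies in
$\ov\DD_i$, the claim follows from Lemma \ref{l3.2}(b). Suppose it lies in another
component. Iterating until the leaf becomes $L$, we get $\pm x\in X_l$, with $l\ne m$ by
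local injectivity. As $Q$ is injective on $\pa\DD_l$ for $l\ne0,m$, we have $l=0$. Hence
$y\in G_1$, and $y_k\in G_{1+k}\cap G_{m+1+k}$ for all $k$. In particular
$X_0\subset\pa\DD_{-m}$. So $Q$ is not injective on $\pa\DD_{-m}$, which forces
$-m\equiv m$. We may thus take $p=2m$.

Let $X$ be the closure of $\{y_k: k+1\equiv0\pmod m\}$. It lies in $G_0\cap G_m$, so by
\eqref{3.4} it avoids the interior of $I$. Therefore $Q^m$, viewed as a map from
$X\subset\pa\DD_m$ to $X\subset\pa\DD_0$, weakly preserves cyclic order. Two disjoint
Jordan domains induce opposite cyclic orders on their common boundary points. So
$Q^m:X\to X$ extends to a monotone circle map of degree $-1$, and every orbit of such a
map converges to an orbit of period at most two. Since $Q$ is expanding on $\Cal J_Q$, the
point $y$ is preperiodic. But then $x\in X_0$ is one of the $y_k$, contrary to Lemma
\ref{l3.3}.
\qed

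By a {\it pullback} of an open set $D$ of {\it depth} $k$ we mean a component of
$F^{-k}(D)$.

\begin{proposition}\label{p4.3}
If $D$ is an open disk of sufficiently small diameter that meets $\Cal J_F$, then the
diameters of its pullbacks tend to $0$ uniformly as their depth tends to infinity. Given
$\delta>0$, all pullbacks of $D$ have diameter less than $\delta$, once $D$ is small
enough.
\end{proposition}

\demo
We first show that, after decreasing $\delta_0$, each nondegenerate continuum $K$ that
meets $\Cal J_F$ has a forward image of diameter greater than $\delta_0$. If
$K\not\subset\Cal J_F$, this holds because a point of $K$ is attracted to the central
cycle. Let $K\subset\Cal J_F$.

If $c_*\in F^k(K)\cap F^{k+jp}(K)$ for some $k$ and some $j\ge1$, then $F^{k+jp+1}(K)$
contains $\pi(y_0)$ and $\pi(y_{jp})$, and Lemma \ref{l4.2} applies. Otherwise, for large
$k$, the set $F^k(K)$ contains no collapsed leaf. Then $\pi^{-1}(F^k(K))$ is a
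nondegenerate continuum in $\Cal J_Q$, and $Q$ expands it to a definite size. Continua of
definite size in $\Cal J_Q$ have $\pi$-images of definite size, by compactness, since
$\pi$ is at most two-to-one on $\Cal J_Q$.

By compactness of the space of continua, there is $t(\delta)$ such that every continuum of
diameter at least $\delta$ that meets $\Cal J_F$ exceeds diameter $\delta_0$ at some time
in $[1,t(\delta)]$. After that it does so at least once every $t(\delta_0)$ steps. Since
$F$ is finite-to-one, its diameter stays above some $\delta_1>0$, independent of $\delta$,
from time $t(\delta)$ on. So if $\diam D<\delta_1$, pullbacks of depth at least
$t(\delta)$ have diameter at most $\delta$. Pullbacks of bounded depth are small when $D$
is, again because $F$ is finite-to-one.
\qed

From now on, a {\it small disk} is an open disk that meets $\Cal J_F$, satisfies the
conclusion of Proposition \ref{p4.3}, and has all its pullbacks disjoint from the central
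cycle. Its pullbacks are again small disks. Each pullback of positive depth is mapped onto
its image with degree two if it contains $c_*$, and with degree one otherwise.

\begin{lemma}\label{l4.4}
If $c_*$ is recurrent, there are small disks $c_*\in N\subset D_1\Subset D_2$ such that
every pullback of $D_2$ of positive depth that meets $N$ is contained in $N$.
\end{lemma}

\demo
Take small disks $c_*\in O_0\Subset O_1\Subset O_2\Subset O_3$. Choose $t$ so that, for
$i=0,2$, each pullback of $O_3$ of depth at least $t$ that meets $O_i$ lies in $O_{i+1}$.
Choose a large $k$ with $F^k(c_*)\in O_0$, and let $D_i$ be the pullback of $O_i$ of depth
$k$ containing $c_*$. Since $c_*$ is not periodic, we can arrange that no pullback of $D_3$
of depth $1,\dots,t-1$ meets $D_3$. Applying $F^k$ to the deeper pullbacks, we see that for
$i=0,2$,
\beq
\text{a pullback of $D_3$ of positive depth that meets $D_i$ lies in $D_{i+1}$.}
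\label{4.2}
\eeq

Let $E_l$ be the union of the pullbacks of $D_2$ of depths $1,\dots,l$. We show by
induction on $l$ that the component of $D_2\cup E_l$ containing $D_2$ lies in $D_3$. Let $Z$
be a component of $E_l$, and let $j$ be the least depth of a pullback in $Z$. Then $F^j(Z)$
is a connected subset of $D_2\cup E_{l-j}$ containing $D_2$, so it lies in $D_3$. Thus $Z$
lies in a pullback of $D_3$ of positive depth, and \eqref{4.2} completes the induction.

It follows that each component of $E=\bigcup E_l$ lies in a pullback of $D_3$ of positive
depth. By \eqref{4.2}, the union of $D_0$ with the components of $E$ that meet it lies in
$D_1$. We obtain $N$ by filling in the holes of this union.
\qed

\section{Capacities}\label{s5}

We now bring in the conformal structures of the maps $R_n$. Since $Q$ is hyperbolic, there
is $\varrho<1$ with the following property. If $D$ is a round disk centered on $\Cal J_Q$
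and all branches of all $Q^{-k}$ are univalent on the concentric disk of twice the radius,
then
\beq
\sum_{W}(\diam W)^2\le C\varrho^k,
\label{5.1}
\eeq
where $W$ runs over the components of $Q^{-k}(D)$. (By Koebe's theorem the sum is
comparable to the area of $Q^{-k}(D)$, and the area of the $k$th preimage of a neighborhood
of $\Cal J_Q$ decays exponentially.) Fix an integer $T$ with
\beq
4^{1/T}\varrho<1.
\label{5.2}
\eeq
Choose finitely many triples of small Jordan disks
$A_\alpha\Subset A'_\alpha\Subset A''_\alpha$, with the $A_\alpha$ covering $\Cal J_F$. We
take them so small that all their pullbacks have diameter less than
$\min_{1\le j<T}\operatorname{dist}(F^j(c_*),c_*)$. Then the forward images of a pullback
contain $c_*$ at most once every $T$ steps, so
\beq
\text{a pullback of $A''_\alpha$ of depth $k$ has degree at most $2^{1+k/T}$ over
$A''_\alpha$.}
\label{5.3}
\eeq
Our aim is to bound the numbers
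\beq
\kappa_n=1+\max_\alpha\ \frac1{\operatorname{mod}\chi_n^{-1}(A'_\alpha\setminus\ov A_\alpha)}.
\label{5.4}
\eeq

Let $K\subset O\subset\Sigma$, with $K$ compact and $O$ open. A {\it test sequence} for
$(K,O)$ is a sequence of Lipschitz functions $u_n:\hC\to[0,1]$ with the following property:
there are a neighborhood $K'$ of $K$ and a compact set $O'\subset O$ such that, for large
$n$, we have $u_n=1$ on $\chi_n^{-1}(K')$ and $u_n=0$ outside $\chi_n^{-1}(O')$. Define
$$
\Cal C(K,O)=\inf\ \limsup_{n\to\infty}\ \frac1{\kappa_n}\int_{\hC}|\nabla u_n|^2,
$$
the infimum being over all test sequences. By \eqref{5.4},
\beq
\Cal C(K,A''_\alpha)\le1\quad\text{for each compact }K\subset A_\alpha.
\label{5.5}
\eeq

\begin{lemma}\label{l5.1}
The capacity $\Cal C$ has the following properties.
\begin{enumerate}
\item[(a)] If $K\subset O_1\Subset O_2$, then
$\Cal C(K,O_2)^{-1}\ge\Cal C(K,O_1)^{-1}+\Cal C(\ov O_1,O_2)^{-1}$.
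\item[(b)] Let $O_1$ be a pullback of a small disk $O$, of depth $k$ and degree $d$, and let
$K_1\subset O_1\cap F^{-k}(K)$ be compact. Then $\Cal C(K_1,O_1)\le d\,\Cal C(K,O)$.
\item[(c)] $\Cal C(K,O)$ is always finite.
\end{enumerate}
\end{lemma}

\demo
For (a), take the best convex combination of two test sequences. Their gradients have
disjoint supports.

It suffices to prove (b) for $k=1$. Given a test sequence $u_n$ for $(K,O)$, use
$u_n\circ R_n$ on $\chi_n^{-1}(O_1)$, and $0$ elsewhere. By \eqref{4.1} this is a test
sequence for $(K_1,O_1)$. If $d=2$, the energy at most doubles. If $d=1$, then
$O_1\cap\tau O_1=\emptyset$, so by \eqref{4.1} the map $R_n$ is injective on
$\chi_n^{-1}(O_1)$, and the energy does not increase.

For (c), note that $\Cal C$ is subadditive in $K$, as we see by taking maxima. So it suffices
to find a neighborhood of finite capacity for each point of $K$. For a point outside
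$\Cal J_F$ we use \eqref{3.5} and $\kappa_n\ge1$. For a point of $\Cal J_F$ we use a deep
pullback of some $A''_\alpha$, together with (b), \eqref{5.5} and Proposition \ref{p4.3}.
\qed

\begin{proposition}\label{p5.2}
For each $z\in\Sigma$ and each open set $O\ni z$, we have $\Cal C(\{z\},O)=0$.
\end{proposition}

\demo
For $z\notin\Cal J_F$ this follows from \eqref{3.5}. Let $z\in\Cal J_F$.

Suppose first that $c_*$ is not recurrent, or that the orbit of $z$ does not accumulate at
$c_*$. Take disks $D\Subset D'$ around a limit point of the orbit of $z$. If they are small
enough, then by Proposition \ref{p4.3} the pullbacks of $D'$ along this orbit have bounded
degree. So $z$ has arbitrarily small pairs of neighborhoods $Z\Subset Z'$ with
$\Cal C(\ov Z,Z')$ bounded. Nesting infinitely many of these and using Lemma \ref{l5.1}(a)
gives the result.

Now suppose that $c_*$ is recurrent and that the orbit of $z$ accumulates at $c_*$. Take
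$N,D_1,D_2$ from Lemma \ref{l4.4}, and call the pullbacks of $N$ (of depth $\ge0$)
{\it pieces}. If two distinct pieces meet, the deeper one is compactly contained in the other.
For a piece $Y$, set
$$
\mu(Y)=\inf\{\Cal C(\ov{Y'},Y)^{-1}:\ Y'\text{ a piece},\ Y'\subsetneq Y\}.
$$
It is enough to take the infimum over maximal $Y'$. By Lemma \ref{l5.1}(b),
\beq
\mu(Z)\ge\mu(Y)/d\quad\text{if $Z$ is a pullback of $Y$ of degree $d$.}
\label{5.6}
\eeq

We check that $\mu(N)>0$. Let $Y'\subsetneq N$ be a maximal piece, of depth $j$, and let
$\widehat Y$ be the pullback of $D_2$ of depth $j$ that contains it. Then
$\widehat Y\subset N$. For $0<i<j$, maximality shows that $F^i(Y')$ is disjoint from $N$, so
by Lemma \ref{l4.4} the set $F^i(\widehat Y)$ is disjoint from $N$ as well. Hence $\widehat Y$
has degree at most two over $D_2$, and $\Cal C(\ov{Y'},N)\le2\,\Cal C(\ov D_1,D_2)<\infty$.

Let $N=Y_0\supset Y_1\supset\cdots$ be the {\it critical} pieces, those containing $c_*$. For
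$k\ge1$, we call $Y_k$ a {\it child} of its first forward image that is critical. It has
degree two over that image. We claim that each critical piece $Y$ has at least two children.

Let $r$ be the first return time of $c_*$ to $Y$. Put $Y^0=Y$, and as long as
$F^r(c_*)\in Y^j$, let $Y^{j+1}$ be the pullback of $Y^j$ by $F^r$ that contains $c_*$. Then
$Y^1$ is a child of $Y$. The process stops, since otherwise the $Y^j$ would shrink to $c_*$ and
$c_*$ would be periodic. So $F^r(c_*)\in Y^l\setminus Y^{l+1}$ for some $l\ge0$, and
$$
F^{ir}(c_*)\in Y^{l+1-i}\setminus Y^{l+2-i},\qquad 1\le i\le l+1.
$$
The point $w=F^{(l+1)r}(c_*)$ lies in $Y\setminus Y^1$, and returns to $Y$ by recurrence. The
pullback of $Y$ along its first return has degree one and lies in $Y\setminus Y^1$. Pull this
piece back along the orbit from $w$ to $c_*$. At time $ir$, $1\le i\le l$, the pullback lies in
$Y^{l+1-i}\setminus Y^{l+2-i}$. At the other positive times it lies in one of
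$F(Y^1),\dots,F^{r-1}(Y^1)$. None of these sets contains $c_*$, so we arrive at a second child
of $Y$.

Thus $N$ has at least $2^j$ descendants in the $j$th generation, and by \eqref{5.6} each of them
has $\mu\ge2^{-j}\mu(N)$. Therefore
\beq
\sum_k\mu(Y_k)=\infty.
\label{5.7}
\eeq
Let $Z_k\ni z$ be the pullback of $Y_k$ along the first entry of the orbit of $z$ into $Y_k$. It
has degree one over $Y_k$, so $\mu(Z_k)\ge\mu(Y_k)$. The pieces $Z_k$ are strictly nested and
shrink to $z$. Now \eqref{5.7} and Lemma \ref{l5.1}(a) give $\Cal C(\{z\},O)=0$.
\qed

\section{Maps on the boundary of a bitransitive component}\label{s6}

Proposition \ref{p5.2} holds whether or not the numbers $\kappa_n$ are bounded. We use it twice,
the first time to show that they are.

\begin{proposition}\label{p6.1}
The sequence $\kappa_n$ is bounded.
\end{proposition}

\demo
Suppose not. We may assume that $\kappa_n\to\infty$, and that the maximum in \eqref{5.4} is
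always attained by the same annulus $\Cal A=A'_\alpha\setminus\ov A_\alpha$. Uniformize
$\chi_n^{-1}(\Cal A)$ by a round annulus, and let $\theta_n:\chi_n^{-1}(\Cal A)\to\RR/\ZZ$ be the
argument divided by $2\pi$. This function is harmonic, and its energy is the modulus
$1/(\kappa_n-1)$. We may assume that the images under $\chi_n$ of the measures
$\kappa_n|\nabla\theta_n|^2\,dA$ converge to a finite measure $e$ on $\Sigma$.

Let $K$ be a continuum in an open disk $O\subset\Cal A$. On the disk $\chi_n^{-1}(O)$, the
function $\theta_n$ has a real branch, and
\beq
\limsup_{n\to\infty}\ \Bigl(\osc_{\chi_n^{-1}(K)}\theta_n\Bigr)^2\le\Cal C(K,O)\,e(O).
\label{6.1}
\eeq
To see this, take a test sequence $u_n$, which we may assume smooth. Almost every level set of
$u_n$ in $(0,1)$ contains a closed curve surrounding the continuum $\chi_n^{-1}(K)$. By the
maximum principle, the oscillation is at most the integral of $|\nabla\theta_n|$ along this curve.
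The coarea formula bounds it by $\int|\nabla\theta_n|\,|\nabla u_n|$, and the Cauchy--Schwarz
inequality gives \eqref{6.1}.

By \eqref{6.1} and Proposition \ref{p5.2}, the functions $\theta_n\circ\Psi_n^{-1}$ are
equicontinuous on the annulus $\pi^{-1}(\Cal A)\subset S$. A subsequence converges to a continuous
function $\theta:\pi^{-1}(\Cal A)\to\RR/\ZZ$, which has degree $\pm1$ along essential simple
closed curves. Since $\kappa_n\to\infty$, \eqref{3.5} shows that small closed disks of gap points
have capacity zero. So $\theta$ is locally constant at gap points. As $\theta$ is continuous and
the leaves are locally finite in the Fatou set of $Q$,
\beq
\text{$\theta$ is locally constant outside $\Cal J_Q$.}
\label{6.2}
\eeq
We will show that $\Cal J_Q$ is too small to carry a full turn of $\theta$.

The set $\Cal J_Q$ is locally connected. So we can cover it by finitely many round disks $D_j$,
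centered on it, such that $D_j\cap\Cal J_Q$ lies in a continuum $K_j\subset\Cal J_Q$ with two
properties. First, $\pi(K_j)$ lies in some $A_{\alpha(j)}$. Second, $D_j\cup K_j$ lies in a disk
to which \eqref{5.1} applies. Fix a compact annulus $\Lambda\subset\pi^{-1}(\Cal A)$, smoothly
foliated by essential closed curves $\gamma_s$, $0\le s\le1$. For large $k$, let $\Cal W_k$ be the
collection of components of the sets $Q^{-k}(D_j)$ that meet $\Lambda$. For $W\in\Cal W_k$, let
$o(W)$ be the oscillation on $W\cap\Cal J_Q$ of a real branch of $\theta$.

Given $W$, let $K_W\supset W\cap\Cal J_Q$ be the corresponding lift of $K_j$, and let $O_W$ be the
pullback of $A''_{\alpha(j)}$ of depth $k$ that contains $\pi(K_W)$. For large $k$ we have
$O_W\subset\Cal A$, by Proposition \ref{p4.3}. From \eqref{5.3}, \eqref{5.5}, Lemma \ref{l5.1}(b)
and \eqref{6.1}, we get
$$
o(W)^2\le2^{1+k/T}e(O_W).
$$
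For fixed $j$, any two of the sets $O_W$ are equal or disjoint. Each arises from at most
$2\cdot2^{1+k/T}$ sets $W$, as we see by counting the preimages of one point of $K_j$, using
\eqref{5.3} and the fact that $\pi$ is at most two-to-one on $\Cal J_Q$. Hence
\beq
\sum_{W\in\Cal W_k}o(W)^2\le C\,4^{k/T}.
\label{6.3}
\eeq

A real lift of $\theta$ along $\gamma_s$ takes all values in an interval of length one. By
\eqref{6.2}, all but countably many of these are taken on $\Cal J_Q$. The values taken on
$W\cap\Cal J_Q$ lie in at most two intervals of length $o(W)$; we allow two because $W$ may be
near the base point of $\gamma_s$. Therefore
$$
1\le2\sum_{W\cap\gamma_s\ne\emptyset}o(W).
$$
The set of $s$ for which $\gamma_s$ meets $W$ has measure at most $C\diam W$. Integrating in $s$,
and using \eqref{5.1} and \eqref{6.3}, we find
$$
1\le C\sum_{W\in\Cal W_k}o(W)\diam W\le C\bigl(4^{1/T}\varrho\bigr)^{k/2},
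$$
where the constants do not depend on $k$. By \eqref{5.2}, this is false for large $k$.
\qed

We turn to the proofs of the theorems stated in \S\ref{s1}.

\medskip
\noindent{\it Proof of Theorem \ref{t1.1}.}
Take $z\in\Sigma$, and a disk $O\ni z$ whose closure misses some point of the central cycle. Then
the complement of $\chi_n^{-1}(O)$ contains a fixed spherical disk around one of the points
$a_i(R)$, for all large $n$. By Propositions \ref{p5.2} and \ref{p6.1}, for each $M$ there is a
closed disk neighborhood $K$ of $z$ such that, for large $n$, the annulus
$\chi_n^{-1}(O\setminus K)$ has modulus greater than $M$. So the spherical diameter of
$\chi_n^{-1}(K)$ is as small as we please.

It follows that the maps $\Psi_n^{-1}:S\to\hC$ are equicontinuous. Any limit $\Phi$ is a
continuous surjection, constant on each leaf, and satisfies
$$
\Phi\circ g=R\circ\Phi,\qquad\Phi\circ H_i=\varphi_i^R.
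$$
Every gap point is eventually mapped into some $H_i(\DD)$, so $\Phi$ sends gap points into the
Fatou set of $R$. Hence $\Cal J\subset\Phi(\Cal J_Q)$. For the converse, choose $\xi\in\Cal J_Q$
with $\Phi(\xi)\in\Cal J$. The iterated $Q$-preimages of $\xi$ are dense in $\Cal J_Q$, and $\Phi$
sends them into $\Cal J$. Thus $\Cal J=\Phi(\Cal J_Q)$. Being a continuous image of a locally
connected continuum, $\Cal J$ is locally connected.
\qed

\noindent{\it Proof of Theorem \ref{t1.2}.}
If $\Cal J$ is connected and locally connected, then so is the boundary of each Fatou component.
Hence we may assume that $R$ is not geometrically finite, and after surgery that $R\in V$. In
particular $R\notin\Cal B$.

If $R\in\pa\Cal B$, then $R$ lies on the boundary of one of the finitely many components $B$. Since
(A) fails, its limiting angles are not periodic, and Theorem \ref{t1.1} applies.

Otherwise $R$ lies in a component $\Cal W$ of $V\setminus\ov{\Cal B}$. By Proposition \ref{p2.1}, we
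may assume that $\Cal W$ is a non-hyperbolic stable component. Since (B) fails,
$\pa\Cal W\setminus\Cal E$ has positive harmonic measure. Theorem \ref{t1.1} applies to each map in
this set, so by Proposition \ref{p2.2} each $\pa U_i$ is locally connected.

Finally, let $\Cal O$ be any component of the basin, with Riemann map $\psi$. For some $k$, the map
$R^k\circ\psi$ is the composition of $\varphi_0^R$ with a Blaschke product, so it extends
continuously to $\ov\DD$. Since $R^k$ is finite-to-one and cluster sets are connected, $\psi$ extends
continuously too.
\qed

\noindent{\sc Remark.} The argument needs $\zeta$ to be non-periodic already in Lemma \ref{l3.1}. For
periodic $\zeta$, leaves can share endpoints, and collapsing them produces a periodic critical point.
Proposition \ref{p4.3} and the divergence \eqref{5.7} then fail. This is the only source of the
exceptional set.

\appendix
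\section{Examples}\label{sa}

We give two illustrations of the range of \S\S\ref{s1}--\ref{s6}.

\medskip
\noindent{\bf Example 1.} For $p=3$, the curve $V$ consists of the maps
$$
R(z)=\frac{(z-a)(z-1)}{z^2},\qquad a\ne0,
$$
with cycle $0\mapsto\infty\mapsto1\mapsto0$ and free critical point $c=2a/(a+1)$. There are two
bitransitive components, centered at $a=-1$ and $a=1$. A bifurcation parameter that lies on the
boundary of neither is not exceptional. This is so whether the map has a Cremer cycle, is infinitely
renormalizable, or has a critical orbit that is dense in $\Cal J$. For such maps only Proposition
\ref{p2.1} is needed. It shows that each $\pa U_i$ is locally connected, and then
$\lambda(\pa U_i)=0$ by Corollary \ref{c1.3}.

\medskip
\noindent{\bf Example 2.} Let $p\ge2$, and let $R\in\pa B$ have a limiting angle $\zeta$ that is
recurrent, but not periodic, under squaring. Almost every angle has this property. By \eqref{3.4} and
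\eqref{3.6}, the points $y_{jp-1}$ accumulate on $\{x,-x\}$. Since $\Phi(L)=c$ and
$\Phi(y_k)=R^{k+1}(c)$, the critical point $c$ lies in $\Cal J$ and is recurrent. So $R$ is not
geometrically finite, and the results of \cite{HT} give no information about it. Theorem \ref{t1.1}
shows that $\Cal J$ is locally connected, with no restriction on the rate of recurrence.

\end{document}
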